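\documentclass[11pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{conjecture}[theorem]{Conjecture}
\newtheorem{claim}[theorem]{Claim}
\newcommand{\E}{\mathbb{E}}
\newcommand{\Pb}{\mathbb{P}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\Cov}{\operatorname{Cov}}
\title{Almost linearly many sums of $k$-fold products\\ of real and complex numbers}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Balog and Roche-Newton proved that sums of $4^{k-1}$ products, each of $k$ elements of a finite set $A$ of real or complex numbers, take $\gg_k|A|^k$ values. They conjectured that for real sets $k$ summands are enough. We prove that $k^{1+o(1)}$ summands give the optimal exponent: for every $\delta>0$ there is a constant $K(\delta)$ such that, for all $k$, all $m\geq K(\delta)k^{1+\delta}$ and all finite $A\subset\C$,
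$$|mA^{(k)}|\geq|A|^{k-o(1)}\qquad\text{as }|A|\to\infty.$$
No such bound holds with $m<k$.
\end{abstract}

\section{Introduction}

For a finite set $A\subset\C$, write
$$mA:=\{a_1+\cdots+a_m:a_i\in A\},\qquad A^{(k)}:=\{a_1\cdots a_k:a_i\in A\},$$
and let $\lambda\cdot A$ denote a dilate of $A$. Erd\H{o}s and Szemer\'edi \cite{ES} conjectured that, for a set of integers, one of $kA$ and $A^{(k)}$ has at least $|A|^{k-o(1)}$ elements, and Bourgain and Chang \cite{BC} obtained an exponent which tends to infinity with $k$. Over the reals the conjecture is false. Bloom, Sawin, Schildkraut and Zhelezov \cite{BSSZ} found counterexamples in number fields of large degree.

The exponent $k$ survives if the two operations are combined. Building on a geometric argument of Solymosi, Balog and Roche-Newton \cite{BRN} proved that
\begin{equation}\label{step}
|4mA^{(l+1)}|\gg|A|\,|mA^{(l)}|
\end{equation}
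for all finite $A\subset\C$ and all $m,l\geq1$ (combine their Theorem 3.2 and Lemma 3.4), and hence that
\begin{equation}\label{BRN}
|4^{k-1}A^{(k)}|\gg_k|A|^k.
\end{equation}
They expected that far fewer summands would do.

\begin{conjecture}[Balog and Roche-Newton]\label{conj}
Every finite $A\subset\mathbb R$ satisfies $|kA^{(k)}|\gg_k|A|^k$.
\end{conjecture}

Garaev and Konyagin \cite{GK} recently showed that $\sum_{i=1}^k(x_2-x_1)^{i-1}x_1^{k-i}x_{i+2}$ takes $\gg_k|A|^k$ values on any finite $A\subset\C$. When expanded, this polynomial is a signed sum of $2^k-1$ products. All the proofs of the exponent $k$ for real sets that we know of use exponentially many summands.\footnote{A later preprint of Garaev and Konyagin \cite{GK2} also concerns sums of products. Its text was not available to us, and we make no comparison with it.} The purpose of this paper is to make the number of summands almost linear.

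\begin{theorem}\label{main}
For every $\delta>0$ there is a constant $K(\delta)$ with the following property. If $k\geq1$, $m\geq K(\delta)k^{1+\delta}$ and $\epsilon>0$, then every finite $A\subset\C$ satisfies
$$|mA^{(k)}|\gg_{\delta,k,\epsilon}|A|^{k-\epsilon}.$$
\end{theorem}

Neither exponent can be improved. If $A=\{1,\dots,n\}$ then $|mA^{(k)}|\leq m|A|^k$, and if $A$ is a geometric progression then $|mA^{(k)}|\leq(k|A|)^m$, so that $m\geq k$ is necessary. Thus Conjecture \ref{conj} holds, even over $\C$, up to a factor $k^{o(1)}$ in the number of summands and a factor $|A|^{o(1)}$ in the bound. We do not remove these two factors, and for bounded $k$ the theorem adds nothing to \eqref{BRN}.

The obstacle to any subexponential bound is that one cannot lose a constant factor at each of $k$ steps. We work in a number field, whose degree we do not control, and look for a linear form $\sum\lambda_ia_i$ from which the digits $a_i\in A$ can be recovered. In Section 2 we show that blocks of digits can be joined cheaply, provided that their height is slightly smaller than the trivial bound. If two nearby elements of $A$ have a large common divisor, a variant of the construction in \cite{GK} provides such blocks. Otherwise the digits have to be recovered one at a time. Section 3 contains the sharp inequalities which this requires at a single place, and Section 4 adds them up with the product formula. The theorem is deduced in Section 5.

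The idea of setting the product formula against positive definite kernels at all places comes from the proof of the weak pinned distance theorem \cite{OAI}; see also Lu's work on dot products \cite{Lu}. We use standard facts on sum sets and entropy, for which we refer to \cite{TV} and \cite{CT}. Implied constants are absolute unless a subscript says otherwise, $c_*$ denotes a positive absolute constant, and $x^\pm=\max(\pm x,0)$.

\section{Heights and Blocks}

We may assume that $0\notin A$. By the Nullstellensatz, some ring homomorphism $\mathbb Q[A]\to\overline{\mathbb Q}$ is injective on $A\cup\{0\}$, and it does not increase $|mA^{(k)}|$. So we may assume that $A$ lies in a number field $\mathbb K\subset\C$.

Let $|\cdot|_v$ run over the places of $\mathbb K$, each extending a standard absolute value of $\mathbb Q$. We write $\int$ for summation over $v$ with weights $w_v=[\mathbb K_v:\mathbb Q_v]/[\mathbb K:\mathbb Q]$, and $1_\infty$ for the indicator of the infinite places. Then $\int1_\infty=1$, and the product formula says that $\int\log|x|_v=0$ for $x\neq0$. Put $h(x_1,\dots,x_r)=\int\log\max_i|x_i|_v$.

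Let $C$ be a large integer. Choose $b_1,b_2\in A$ to maximise $h(b_1,b_2)$, and then choose $b_3,\dots,b_C\in A$ in turn to maximise $h(b_1,\dots,b_l)$. Define
$$M_v=\log\max_{l\leq C}|b_l|_v,\quad h_0=\int M_v,\quad y_v(a)=\log|a|_v-M_v,\quad p_v=y_v^+,\quad\zeta_v=y_v^-.$$
We think of $p_v(a)$ and $\zeta_v(a)$ as the poles and zeros of $a$. The quantity $\Gamma(b,c)=h_0-h(b,c)$ measures the common divisor of $b$ and $c$, and its least value on $A\times A$ is $\Gamma_0=\Gamma(b_1,b_2)$. Each of the $C-2$ greedy steps increased the height by at least $\int p_v(a)$, whichever $a\in A$ we take. Hence, for all $a,b,c\in A$,
\begin{equation}\label{hull}
\int p_v(a)\leq\Pi:=\frac{\Gamma_0}{C-2},\qquad\int\min(\zeta_v(b),\zeta_v(c))\leq\Gamma(b,c)+2\Pi.
\end{equation}
Call the pair $(b,c)$ \emph{oriented} if the places with $\zeta_v(c)\leq\zeta_v(b)$ contribute at least half of the last integral. One of $(b,c)$ and $(c,b)$ is always oriented.

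\begin{lemma}\label{glue}
There is an absolute constant $K_1$ such that the following holds. Let $(b,c)$ be oriented, let $\Gamma=\Gamma(b,c)$ and let $n$ be even. Suppose that a finite set $\Sigma\subset\mathbb K$ and real numbers $B_v$, almost all zero, satisfy
$$\int(\log|\sigma|_v-B_v)^+\leq\frac{n\Gamma}{1000}\quad(\sigma\in\Sigma),\qquad\int B_v\leq n(h_0-0.8\Gamma)-K_1\log C.$$
Then there are numbers $\beta_j$, with $c^{nj}\beta_j$ a sum of at most $201C$ products of $nj$ elements of $A$, such that $|\beta_0\cdot\Sigma+\dots+\beta_{r-1}\cdot\Sigma|\gg_r|\Sigma|^r$ for every $r$.
\end{lemma}

\begin{proof}
Put $\rho_0=(b/c)^n$ and $\rho_l=(b_l/c)^{n/2}$ for $1\leq l\leq C$. Let
$$z_v=\log\max_{l\geq0}|\rho_l|_v=n\max(y_v(b),y_v(c)/2)-ny_v(c).$$
By the orientation and \eqref{hull},
$$\int z_v\geq nh_0-n\int\min(\zeta_v(b),\zeta_v(c)/2)\geq n(h_0-0.76\Gamma).$$
Take $\beta_j=\rho_0^j+\sum_{l\geq1}t_{jl}\rho_l^j$, with the $t_{jl}$ independent and uniform in $\{1,\dots,200\}$. For $j\geq1$, measure the cancellation by $e_{j,v}=\min(z_v^+,(jz_v-\log|\beta_j|_v)^+)$. If $|\rho_0^j|_v>(400C)^{1_\infty}\max_{l\geq1}|\rho_l^j|_v$, then $e_{j,v}\leq1_\infty$. At any other place,
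$$z_v^+\leq n\min(\zeta_v(b),\zeta_v(c))+O(1_\infty\log C).$$
At such a place, vary only the coefficient of the largest $\rho_l^j$ with $l\geq1$. All but at most one of its $200$ values give $e_{j,v}\leq\log^-|200!|_v+O(1_\infty\log C)$. So the $t_{jl}$ can be fixed with $\int e_{j,v}\leq0.01n\Gamma+O(\log C)$.

Write $P_v(\sigma)=(\log|\sigma|_v-B_v)^+$ and $P_{i,v}=\min(z_v^+,(P_v-(i-1)z_v^+/2)^+)$, so that $\sum_{i\geq1}P_{i,v}\leq2P_v$. Pass to a subset of $\Sigma$ of size $\gg_r|\Sigma|$ on which each $\int P_{i,v}$ with $i<r$ varies by at most $n\Gamma/(1000r)$. Suppose that $\sum_{i\leq j}\beta_i(\sigma_i-\sigma_i')=0$ for elements of this subset, where $j<r$ and $\sigma_j\neq\sigma_j'$. Then $j\geq1$, since $\beta_0>0$. At every place,
\begin{multline*}
\log|\sigma_j-\sigma_j'|_v\leq B_v-z_v^++e_{j,v}+P_v(\sigma_j)+P_v(\sigma_j')\\
+\sum_{i=1}^j\big(P_{i,v}(\sigma_{j-i})+P_{i,v}(\sigma'_{j-i})\big)+O(1_\infty\log C).
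\end{multline*}
This is trivial if $z_v^+\leq1_\infty$, or if $e_{j,v}$ or one of the $P_{i,v}$ equals $z_v^+$. Otherwise it follows by solving for $\sigma_j-\sigma_j'$, because
$$\log|\beta_{j-i}\sigma_{j-i}/\beta_j|_v\leq B_v+e_{j,v}+P_{i,v}(\sigma_{j-i})-(i+1)z_v/2+O(1_\infty\log C).$$
The product formula now gives $0\leq(-0.8+0.76+0.01+0.008)n\Gamma-(K_1-O(1))\log C$, which is false for large $K_1$. So the sums formed from the subset are distinct.
\end{proof}

The construction in \cite{GK} uses subtraction. The next lemma removes it, by iterating Ruzsa's triangle inequality in the manner of Glibichuk and Konyagin \cite{GlK}.

\begin{lemma}\label{sign}
Let $Z,\Sigma\subset\C$ be finite and non-empty, let $c\neq0$, and put $S=\Sigma+\Sigma$. If $|Z+(b-c)\cdot S|=|Z||S|$, then $Y=Z+b\cdot S+c\cdot S$ satisfies $|3Y|\geq|Z||\Sigma|$.
\end{lemma}

\begin{proof}
Let $U=Z+b\cdot S$, $V=c\cdot S$, $T=|Z||S|$ and $D=|S|/|\Sigma|$. For any finite $X$ we have $T|X|\leq|U-V||X|\leq|U+X||V+X|$. Taking $X=c\cdot\Sigma$, and using Pl\"unnecke's inequality $|3\Sigma|\leq D^3|\Sigma|$, gives $|Y|\geq TD^{-3}$. Taking $X=Y$ and then $X=2Y$ gives $|2Y|\geq TD^{-3/2}$ and $|3Y|\geq TD^{-3/4}\geq T/D$.
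\end{proof}

\begin{lemma}\label{dich}
There is an absolute constant $K_0\geq1$ such that, if $C$ is large and $k,|A|$ are large in terms of $C$, one of the following holds.
\begin{enumerate}
\item[(i)] $|mA^{(k)}|\gg_{k,C}(|A|/\log|A|)^k$ for some $m=O_C(k)$.
\item[(ii)] $A$ has a partition into at most $|A|/\log|A|$ classes, such that $\Gamma(b,c)<K_0$ whenever $b\neq c$ lie in the same class.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $\varrho$ be the largest number for which some $X\subset A$ with $|X|\geq|A|/\log|A|$ satisfies $|a-a'|\geq\varrho\max(|a|,|a'|)$ for all distinct $a,a'\in X$. If $\varrho\geq1/2$, each dyadic annulus contains $O(1)$ points of $X$. Then $X$ has a subset of size $\gg|X|$ whose moduli grow by factors of at least $3$, so $|kA|\gg_k|X|^k$ and (i) holds.

Suppose that $\varrho<1/2$. A maximal subset of $A$ satisfying the strict form of the separation condition has fewer than $|A|/\log|A|$ points. Use these as the centres of classes. Any $b,c$ in one class then satisfy $|b-c|\leq8\varrho|c|$ and $|b|\leq4|c|$. If (ii) fails, there is such a pair which is oriented and has $b\neq c$ and $\Gamma=\Gamma(b,c)\geq K_0$.

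Let $n$ be the largest even integer with $129^n\leq(C-2)/1000$. Take $X_1,\dots,X_n\subset X$ of size $\lfloor|X|/n\rfloor$, consecutive in order of increasing modulus, and define
$$\Sigma_1=X_1,\qquad\Sigma_{j+1}=3\big((33\cdot129^jc^j)\cdot X_{j+1}+b\cdot(\Sigma_j+\Sigma_j)+c\cdot(\Sigma_j+\Sigma_j)\big).$$
By induction, the elements of $\Sigma_j$ are sums of a fixed number, at most $129^j$, of terms $b^ic^{j-1-i}a$ with $a\in X$, and they have modulus at most $129^j|c|^{j-1}\max_{a\in X_j}|a|$. Since $33>8\cdot4$, the separation of $X$ verifies the hypothesis of Lemma \ref{sign} at each step. Thus $|\Sigma_n|\geq|X_1|^n$.

Put $B_v=(n-1)\log\max(|b|_v,|c|_v)+M_v+1_\infty n\log129$. By \eqref{hull}, each $\sigma\in\Sigma_n$ has $\int(\log|\sigma|_v-B_v)^+\leq129^n\Pi\leq\Gamma/1000$. Also $\int B_v=nh_0-(n-1)\Gamma+O(n)$. As $n\geq10$ and $\log C=O(n)$, Lemma \ref{glue} applies if $K_0$ is a large absolute constant. Use it with $r=\lfloor k/n\rfloor$, multiply by $c^{n(r-1)}$, and apply \eqref{step} a further $k-rn$ times. This gives (i).
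\end{proof}

\section{The Local Setting}

Fix a small $\delta>0$ and put $G=\delta^{-2}$ and $\delta_1=e^{-3/\delta}$. Choose
\begin{equation}\label{order}
1/\eta,\quad G',\quad L,\quad w,\quad j_0,\quad N,\quad C
\end{equation}
in this order, each large in terms of $\delta$ and its predecessors, and let $k$ be any integer which is large in terms of all of them. From now on, a subscript on an implied constant allows dependence on that quantity and on those chosen before it.

\subsection{Two linear forms}

We study $s_j=\lambda_0a_0+\dots+\lambda_ja_j$ for $1\leq j<k$. The $a_i$ are the \emph{digits}. The $\lambda_i$ are homogeneous of degree zero in a tuple $\xi$ of \emph{parameters}, and they are modelled on a sequence $(\lambda_i^*)_{i\in\mathbb Z}$.

\emph{Form I} has parameters $b,c_0,c_1$. Extend $c_i$ with period $2$, and define $\lambda_i=\lambda_i^*$ by $\lambda_0=1$ and $\lambda_i/\lambda_{i-1}=b/c_i$. For this form, $c$ means $c_j$ and $L$ is to be read as $2$.

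\emph{Form II} has parameters $b$, $c$ and $x_{it}$, where $i\in\mathbb Z/L\mathbb Z$ and $1\leq t\leq w$. It also depends on a number $\kappa\in(0,1]$ and on integers
$$n_0=0,\qquad n_i\in[T_i,(1+\delta_1)T_i],\quad\text{where }T_i=N^{\min(i,j_0)}e^{\kappa i}\quad(i\geq1).$$
Put $\gamma_i=\prod_{t}(x_{it}/b)$ and $\lambda_i^*=(b/c)^i\gamma_i$, and define
$$\lambda_i=(1+n_ic/b)(b/c)^i\quad(0\leq i\leq w),\qquad\lambda_i=(1+n_ic/b)\lambda_i^*\quad(i>w).$$
Then $c^i\lambda_i$ is a sum of $1+n_i$ products of $i$ parameters. The factors $\gamma_i$ make it rare for the last term to dominate, and so reduce the error terms. The factors $1+n_ic/b$ give a small gain at the infinite places, and they are units at the finite places where $|c|<|b|$.

In this section we work with a single absolute value, and write $y=\log|\cdot|$, $p=y^+$ and $\zeta=y^-$. By homogeneity, everything also applies to $y_v$. Let $p_\Sigma$ be the sum of $p$ over all the parameters and digits involved, and let $\zeta_{(2)}$ be the second largest value of $\zeta$ among the parameters. Since $\lambda_i/\lambda_j$ contains a positive power of $c$, there is a constant $K=O_k(1)$ such that, whenever $\zeta(c)>\zeta(b)+K1_\infty$,
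\begin{equation}\label{ratio}
\log|\lambda_i/\lambda_j|\leq-\zeta(c)+O_k\Big(1_\infty+p_\Sigma+\max_{x\neq c}\zeta(x)\Big)\qquad(0\leq i<j),
\end{equation}
where $x$ runs over the other parameters. Suppose that two tuples of digits give the same value of $s_j$, and put $f=\log|(a_j-a_j')/c|$. The triangle inequality and \eqref{ratio} give
\begin{equation}\label{crude}
f\leq\zeta(c)+p(a_j)+p(a_j')+1_\infty,\qquad f\leq O_k(1_\infty+p_\Sigma+\zeta_{(2)}).
\end{equation}

Now let all the parameters and digits be independent and identically distributed, and put
$$q(r)=\Pb(\zeta>r),\qquad W=\int_0^\infty q(r)^2\,dr=\E\min(\zeta,\zeta'),\qquad P=\E p.$$
Here $y',\zeta'$ are independent copies of $y,\zeta$, and we assume that $W$ and $P$ are finite. The errors in what follows must be bounded in terms of $W$ and $P$, since we shall have no control of $\E\zeta$.

Define $z$ by $Lz=\log|\lambda^*_{i+L}/\lambda_i^*|$. Let $\ell_i=\log|\lambda_i^*|+\kappa'i$ and $z'=z+\kappa'$, where $\kappa'=\kappa1_{\{0\leq z\leq G'\}}$ for Form II in Section 3.3, and $\kappa'=0$ otherwise. If $z'>0$, put
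$$V_j=\max_{-\infty<i\leq j}\ell_i\ \text{ in Section 3.2},\qquad V_j=\tfrac12\log\sum_{-\infty<i\leq j}e^{2\ell_i}\ \text{ in Section 3.3},$$
and let $g=V_j-V_{j-1}$. If $z'\leq0$, put $g=0$ and regard $[V_{j-1},V_j]$ as empty. Shifting the first index of the $c_i$ or the $x_{it}$ cyclically preserves the law of $\xi$, and has the effect of shifting $j$. By telescoping, \emph{the average of $g$ over these $L$ shifts is $z'^+$}. In the same way, for any $\phi\geq0$,
\begin{equation}\label{damp}
\E\sum_{i<j}\int_{V_{j-1}}^{V_j}\phi(r-\ell_i)\,dr\leq\int_0^\infty\phi(r)\,dr.
\end{equation}
Indeed, we may fix $i$ and sum over $j>i$ instead, and the intervals then tile a subset of $[\ell_i,\infty)$.

We need two more facts about Form II. Let $\mathcal T$ be the event that $\log^-|\gamma_j|>jz'/4$. We have $g\leq Lz'^+$, $z^+\leq\zeta(c)+p(b)$ and $\log^-|\gamma_j|\leq wp(b)+\sum_t\zeta(x_{jt})$. By Cauchy--Schwarz, $\E\min(\zeta,\zeta'/j)\leq W/\sqrt j$ and $\E\min(\kappa,\zeta/j)\leq\sqrt{\kappa W/j}$. Therefore
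\begin{equation}\label{trans}
\E g1_{\mathcal T}\leq L\,\E\min\Big(z'^+,\frac4j\log^-|\gamma_j|\Big)\leq\delta(W+\kappa)+O_w(P)\qquad(j>j_0),
\end{equation}
and $\kappa$ may be omitted if $\kappa'=0$.

Next, the Kolmogorov--Rogozin inequality \cite{Es} states that a sum of $w$ independent copies of $y$ lies in a given interval of length $t>0$ with probability $O((w\Pb(|y-y'|\geq t))^{-1/2})$. Apply it with $t=z$, having fixed $b$ and $c$. As $|z|$ is distributed like $|y-y'|$, the mean of $\Pb(|y-y'|\geq t)^{-1/2}$ at $t=|z|$ is at most $2$. Moreover $|\gamma_j|$ strictly exceeds the other $L-1$ values $|\gamma_i|$ with probability at most $1/L$. Hence
\begin{equation}\label{rare}
\Pb\Big(\max_{0<i<L}\log|\gamma_{j-i}/\gamma_j|<Lz^+\Big)\ll\frac1L+\frac L{\sqrt w}.
\end{equation}

\subsection{The ultrametric case}

Suppose that $y\geq-\tau$, where $\tau\geq0$. Let $\ell_i'$ be the value of $\log|\lambda_i|$ with the factor $1+n_ic/b$ left out. Define the following functions of the values of $y$:
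$$\bar g=\min(g,L\tau),\qquad D=\min\Big(\bar g,\Big(\bar g+\max_{0\leq i<j}\big(\ell_i'-\ell_j'+p(a_i)\big)\Big)^+\Big),$$
$$\Phi=\zeta(c)-\bar g+2D-\int_{\bar g}^\infty\big(2q(r)1_{\{\zeta(a_j)>r\}}-q(r)^2\big)\,dr.$$
The function $\Phi$ will serve as a majorant for $f$. Since $g=\min_{1\leq i\leq L}(\ell_j-\ell_{j-i})^+$, all three are Lipschitz, and they are $O(L\tau)$. If $p_\Sigma=\zeta_{(2)}=0$, then $\bar g=\zeta(c)$ and $D=0$. It follows that
\begin{equation}\label{first}
|\zeta(c)-\bar g|+D\ll_{w,j}\zeta_{(2)}+p_\Sigma.
\end{equation}

\begin{lemma}\label{ultra}
For Form I, $\E\Phi\leq O(W+P)$. For Form II, $\E\Phi\leq3\delta W+O_w(P)$ if $j>j_0$, and $\E\Phi\leq O_{j_0}(W+P)$ if $j\leq j_0$.
\end{lemma}

\begin{proof}
The integral in $\Phi$ has mean $\E\int_{\bar g}^\infty q^2\geq W\,\Pb(g=0)$. So the last assertion follows from \eqref{first}. In general $g\leq Lz^+\leq L\tau+Lp(b)$, whence $\E\bar g\geq\E z^+-LP$. By \eqref{damp} with $\phi(r)=\Pb(p>r)$, the indices with $\ell_i'-\ell_j'=\ell_i-\ell_j$ contribute at most $P$ to $\E D$.

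For Form I these are all the indices, and
$$\E z^+=\E\max\big(y(b),\tfrac12(y(c_0)+y(c_1))\big)-\E y\geq\E\zeta-2W-P.$$
This proves the first assertion. For Form II we have $\E z^+\geq\E\zeta-W-P$. Let $j>j_0$. Outside $\mathcal T$, an index $i\leq w$ contributes at most $p(a_i)$ to $D$, so $\E D\leq\delta W+O_w(P)$ by \eqref{trans}. Finally, $\Pb(g>0)\leq\delta$ by \eqref{rare}.
\end{proof}

\subsection{The complex case}

Now let the common law be a probability measure $\mu$ on $\C\setminus\{0\}$. Let $y_0$ be the least median of $y$, let $R_0=e^{y_0}$, and put $y_*=\E\max(y,y')\in[-W,2P]$. Call $\mu$ \emph{$\alpha$-concentrated} if $\Pb(|y-y_0|>\alpha)\leq\alpha$. Writing $W$ and $P$ as integrals of the distribution function of $y$, one sees that $y_0\leq2P$, that $\E(y-y_0)^+\leq2W+P$, and that
\begin{align}
\E(y-y_0-\alpha)^+&\leq4\alpha W+P&&\text{if $\mu$ is $\alpha$-concentrated},\label{conc}\\
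W+P\geq\alpha^3/4,\quad\Pb(|y-y'|\geq\alpha)&\geq\alpha/2&&\text{if it is not}.\label{nonconc}
\end{align}

We begin with a sum $s=a+u$, where $u=\sum_i\rho_ia_i$ has fixed coefficients. Let $a'$ be a conditionally independent copy of $a$ given $s$, and define
$$\Delta=y_*-\E\log|a-a'|,\qquad\pi_R(t)=\sum_i\E\min\big(1,|\rho_i|^2X_R^2/t^2\big),$$
where $X_R=(|a|/R-1)^+$. Thus $\Delta$ measures how well $s$ locates $a$, and $\pi_R$ measures the effect of digits of modulus greater than $R$. The function $\chi(\theta)=-\frac12\log(1-\theta)+\frac14\theta(1-\theta)$ is increasing and convex on $[0,1)$.

\begin{lemma}\label{gain}
We have $\Delta\geq0$. Moreover, the following hold, where $\alpha>0$ is small.
\begin{enumerate}
\item[(a)] If $\sum|\rho_i|^2\leq e^{-2t}\leq1$, then $\Delta\geq t-O\big(1+W+P+\int_{-t}^0\pi_1(e^r)\,dr\big)$.
\item[(b)] If $\mu$ is $\alpha$-concentrated, $1+\sum|\rho_i|^2\leq1/\theta$ and $\pi_{R_0}(\theta^{-1/2})\leq\alpha$, then $\Delta\geq\chi\big((1-O(\alpha^{1/4}))\theta\big)$.
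\item[(c)] If $\mu$ is $\alpha$-concentrated, $\frac12\leq|\rho_1|\leq2$, $\sum_{i\neq1}|\rho_i|^2\leq\alpha$ and $\pi_{R_0}(1)\leq\alpha$, then $\Delta\geq c_*\log(1/\alpha)-O(1+W+P)$.
\end{enumerate}
\end{lemma}

\begin{proof}
By truncation and Chebyshev's inequality, $u$ lies within $Rt$ of a constant, except with probability
\begin{equation}\label{cheb}
O\Big(t^{-2}\sum|\rho_i|^2+\pi_R(t)\Big).
\end{equation}
Since $a-a'=u'-u$, this also bounds $\Pb(|a-a'|>2Rt)$. Take $R=1$, integrate against $dr$ at the scales $e^r$ in (a), and use $\E\log^+|(a-a')/2|\leq2P$. This proves (a).

For the rest, rescale so that $R_0=1$, which does not change $\Delta$. Let $\omega=a/|a|$ and $\hat a=e^{-|y|}\omega$. With primes now referring to $a'$,
$$\log|a-a'|=\max(y,y')-\Re\sum_{l\geq1}\frac1le^{-l|y-y'|}(\omega\overline{\omega'})^l,$$
the series being summed in the sense of Abel. Conditional independence gives $\Pb(y,y'\leq r)\geq\Pb(y\leq r)^2$, so the first term has mean at most $y_*$. The kernel $e^{-l|y-y'|}$ is positive definite, so Cauchy--Schwarz against the point $y=0$ gives
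$$\Delta\geq\E\sum_{l\geq1}\frac{|m_l|^2}l\geq0,\qquad\text{where }m_l=\E(\hat a^l\mid s).$$
Fix $s$, rotate so that $m_1\geq0$, and write $m_1=2t/(1+t^2)$ with $0\leq t<1$ (if $m_1=1$, the sum is infinite). Completing the squares $|m_l-t^l|^2$, and using Jensen's inequality and $|\hat a|\leq1$, we obtain
\begin{align*}
\sum_l\frac{|m_l|^2}l&\geq(m_1-t)^2-\E\big(\log|1-t\hat a|^2\mid s\big)+\log(1-t^2)\\
&\geq(m_1-t)^2+\log\frac{1+t^2}{1-t^2}\geq\chi(m_1^2).
\end{align*}
So for (b) it suffices to show that $\E|m_1|^2\geq(1-O(\beta))\theta$, where $\beta=\alpha^{1/4}$.

We may assume that $|\E\hat a|^2\leq\theta$. Put $t=\beta\sqrt\theta$, $Z_1=e^{it\Re s}$, $Z_2=e^{it\Im s}$ and $\sigma^2=\Var\hat a=1-|\E\hat a|^2-O(\alpha)$. The variance of a product of independent unimodular variables is at most the sum of their variances. Replacing each digit $a_i$ by $\hat a_i$, and using $|a-\hat a|\leq2X_1$ and Minkowski's inequality, gives
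$$(\Var Z_1+\Var Z_2)^{1/2}\leq\beta\sigma+O(\beta^2).$$
In the same way, $|\E e^{it\Re u}|$ and $|\E e^{it\Im u}|$ are $1-O(\beta^2)$. Also
$$\E|\hat a-\E\hat a|\min(1,tX_1)\ll t\alpha+\sqrt\theta\alpha\ll t\beta,$$
so a Taylor expansion gives $|\Cov(\Re\hat a,Z_1)|+|\Cov(\Im\hat a,Z_2)|\geq t(\sigma^2-O(\beta))$. As $Z_1$ and $Z_2$ are functions of $s$, Cauchy--Schwarz yields $\Var m_1\geq\theta(\sigma^2-O(\beta))$. Adding $|\E\hat a|^2$ proves (b).

For (c), put $\beta=\alpha^{1/10}$. It is enough to show that $\Pb(|a-a'|\leq2\beta)\gg1$. If $\Pb(|a+\rho_1a_1|\leq\beta)\geq1/2$, then some disc of radius $\beta$ has $\mu$-measure at least $1/2$, and we are done. Otherwise apply \eqref{cheb} to $u-\rho_1a_1$ with $t=\beta^4$. There is a constant $u_0$ such that, with probability at least $1/3$,
$$|s-u_0|\geq\beta/2,\qquad|a|=1+O(\beta^4),\qquad|a-(s-u_0)|=|\rho_1|+O(\beta^4).$$
These conditions place $a$ within $O(\beta^{3/2})$ of one of two points determined by $s$. By Cauchy--Schwarz, $a$ and $a'$ are close to the same point with probability $\gg1$.
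\end{proof}

We return to the two forms. Let $a_j'$ be a conditionally independent copy of $a_j$ given $(\xi,s_j)$, and define
$$\Lambda_j(\mu)=\E\log|(a_j-a_j')/c|\in[-\infty,\infty).$$
The positive part is integrable, with mean $O_k(1+W+P)$, by \eqref{crude}. Let $U=\E\min(|y-y'|,G)$ if $\mu$ is $\eta$-concentrated, and let $U=0$ otherwise. Note that $U\leq1$.

\begin{lemma}\label{complex}
Let $\mu$ be a random law, and denote averages over $\mu$ by bars. Suppose that $\bar W+\bar P\leq5K_0$. For Form I,
$$\bar\Lambda_j\leq-c_*\bar U+O(\bar W)+O_N(\bar P).$$
For Form II and any $\kappa\in(0,1]$, the integers $n_i$ can be chosen so that
\begin{align*}
\bar\Lambda_j&\leq-\kappa/2+O(\delta)(\bar W+\bar U+\kappa)+O_N(\bar P)&&(j>j_0),\\
\bar\Lambda_j&\leq-\tfrac14\log N+O_{j_0}(1)&&(j\leq j_0).
\end{align*}
\end{lemma}

\begin{proof}
Fix $\mu$. Given $\xi$, let $\Delta$ be the quantity in Lemma \ref{gain} for $\rho_i=\lambda_i/\lambda_j$. (If $\lambda_j=0$, we use only $\Delta\geq0$, which holds under any conditioning.) Averaging over the cyclic shifts gives
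\begin{equation}\label{split}
\Lambda_j\leq\E(g-\Delta)+\begin{cases}2W+2P&\text{for Form I},\\-\kappa\,\Pb(0\leq z\leq G')&\text{for Form II}.\end{cases}
\end{equation}
When $g>0$, put $\theta=1-e^{-2g}$ and $\rho_i^*=e^{\ell_i-\ell_j}$ for all integers $i<j$. Then $1+\sum\rho_i^{*2}=1/\theta$ and $\chi(\theta)=g+\frac14\theta(1-\theta)$. Define $\pi_R^*$ using the $\rho_i^*$, and let
$$J_R=\int_{V_{j-1}}^{V_j}\pi_R^*(e^{r-\ell_j})\,dr\geq g\,\pi_R^*(\theta^{-1/2}).$$
By \eqref{damp}, $\E J_R\ll\E\min(x,x^2)$, where $x=\log^+(|a|/R)$. Hence $\E J_1\ll P$. Let $\mathcal E_\alpha$ be the event that $g>0$ and $\pi^*_{R_0}(\theta^{-1/2})>\alpha$. For $\eta$-concentrated $\mu$, \eqref{conc} gives
\begin{equation}\label{poles}
\E g1_{\mathcal E_\alpha}\ll(\eta W+P)/\alpha.
\end{equation}
Note also that $\int_{-g}^0\pi_1^*(e^r)\,dr\ll J_1$ when $g\geq1$.

\medskip\noindent\emph{Form I.} Here $|\rho_i|=\rho_i^*$, so Lemma \ref{gain}(a) gives
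\begin{equation}\label{loss}
g-\Delta\leq O(1+W+P+J_1).
\end{equation}
Suppose that $\mu$ is $\eta$-concentrated. Take $\alpha$ small in terms of $G$; we may assume that $\eta\leq\alpha/G$. If $g>G+1$ then $y(b)-y(c)>G$, which has probability at most $U/G$, and in this case we use \eqref{loss}. If $g\leq G+1$ and $\mathcal E_\alpha$ fails, Lemma \ref{gain}(b) gives $\Delta-g\geq\theta(1-\theta)/8\geq0$.

Consider the event $y_0-\eta\leq y(c_j)\leq y_0\leq y(b)\leq y_0+\eta$. It has probability at least $1/5$, and it is independent of $x=(y_0-y(c_{j-1}))^+$. On this event, if $x>0$ then
$$\min(x,1)\ll\theta=\frac{1-|c_0c_1/b^2|^2}{1+|c_j/b|^2}\leq\frac23.$$
Also $\frac12\leq|\rho_{j-1}|\leq1$, and for $x\geq1$ the other $|\rho_i|^2$ have sum $O(e^{-2x})$. Use the bound just proved when $x$ is bounded, and Lemma \ref{gain}(c) with parameter $e^{-\min(x,G)}$ when $x$ is large. Outside $\mathcal E_\alpha$, this gives $\Delta-g\geq c_*\min(x,G)-O(W+P)$. Since $\min(x,G)\ll Gg$ here, \eqref{poles} shows that the event $\mathcal E_\alpha$ costs $O(W)+O_G(P)$ in all. Finally $U\leq2\E\min(x,G)+O(W+P)$. Therefore
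$$\Lambda_j\leq-c_*U+O(U/G)+O(W)+O_G(P),$$
as required. The same argument applies with $G$ replaced by a large absolute constant and $\eta$ by a small absolute constant $\eta_0$, and it gives $\Lambda_j\leq O(W+P)$ for $\eta_0$-concentrated $\mu$. For the remaining $\mu$, this bound follows from \eqref{loss} and \eqref{nonconc}.

\medskip\noindent\emph{Form II: the choice of $n_j$.} We have
\begin{equation}\label{tail}
\Pb(z>G')\leq\delta^2(U+W+P).
\end{equation}
For $\eta$-concentrated $\mu$ this is Markov's inequality. Otherwise it follows from \eqref{nonconc} and $\Pb(z>G')\leq2P/G'+\sqrt{2W/G'}$. Put $\psi=\log^-|1+n_jc/b|$ and $Q=1_{\{z>G'\}}\min(\psi,Lz)$. If $\psi>1$ for some permitted $n_j$, then $|b/c|\asymp T_j$ and $Lz\ll L\log T_j$. So the average of $Q$ over the permitted $n_j$ is $O(\log(1/\delta_1))1_{\{z>G'\}}$. By \eqref{tail}, each $n_j$ can be chosen so that $\overline{\E Q}\ll\delta(\bar U+\bar W+\bar P)$. For any choice, and $0\leq i<j$,
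\begin{equation}\label{echo}
\frac{|1+n_ic/b|}{|1+n_jc/b|}\leq\begin{cases}(1+O(\delta_1))e^{-\kappa(j-i)}&\text{if }0\leq z\leq G',\\5e^\psi&\text{always}.\end{cases}
\end{equation}

\medskip\noindent\emph{Form II with $j>j_0$.} By \eqref{split} and \eqref{tail}, it suffices to show that
$$\E(g-\Delta)\leq\E Q+O(\delta)(W+U+\kappa)+O_N(P).$$
Since $\Delta\geq0$, we may assume that $g>0$, and by \eqref{trans} we may discard the event $\mathcal T$. For $i\leq w$ we then have $e^{iz'-\ell_j}\leq e^{-jz'/2}$, while at least $\lfloor j/2L\rfloor\geq(w+1)/\delta_1$ of the $\rho_i^*$ are at least $e^{-jz'/2}$. So if $z\leq G'$, \eqref{echo} gives
$$\sum|\rho_i|^2\leq(1+O(\delta_1))\sum\rho_i^{*2},\qquad\pi_R\ll\pi_R^*.$$
If $z>G'$, the same holds after the $\rho_i$ are divided by $5e^\psi$. In both cases, Lemma \ref{gain}(a) gives
\begin{equation}\label{loss2}
g-\Delta\leq O(1+W+P)\min(g,1)+O(J_1)+Q.
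\end{equation}

Suppose that $\mu$ is not $\eta$-concentrated. By \eqref{nonconc} and the Kolmogorov--Rogozin inequality, replacing $Lz^+$ by $Lz^++2L$ in \eqref{rare} adds $O_L(w^{-1/2})$ to the probability. Outside the enlarged event, $\theta\leq e^{-2L}$. Hence $\E\min(g,1)\leq\delta\eta^3$, and \eqref{loss2} and \eqref{nonconc} give the required bound.

Suppose that $\mu$ is $\eta$-concentrated. Jensen's inequality over the cyclic shifts gives $\Pb(g>1/\delta)\leq\E\min(\delta g,1)\leq\delta(U+\kappa)$ and $\E\theta\ll U+\kappa$. Also $\Pb(z>G')\leq\delta^2U$. So \eqref{loss2} deals with the cases $g>1/\delta$ and $z>G'$, and \eqref{poles} deals with $\mathcal E_\alpha$ for $\alpha=\delta_1^4$. In the remaining case, Lemma \ref{gain}(b) gives $g-\Delta\leq O(\delta_1e^{2/\delta})\theta\leq\delta\theta$.

\medskip\noindent\emph{Form II with $j\leq j_0$.} Repeating the proof of \eqref{crude} with \eqref{echo}, and using the first bound in \eqref{crude} when $z<0$ or $\psi>z>G'$, gives $f\leq O_{j_0}(1+p_\Sigma+\zeta_{(2)})+Q$. Since $\bar W+\bar P\leq5K_0$, there is $Y=O_{j_0}(1)$ such that, with average probability at least $1/4$, all the parameters have $|y|\leq Y$. On this event the left side of \eqref{echo} is $O_{j_0}(1/N)$, so $f\leq O_{j_0}(1+p_\Sigma)-\log N$. Taking expectations completes the proof.
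\end{proof}

\section{The Global Setting}

Fix $\delta$ and $k$, and consider a sequence of sets $A$, with $|A|\to\infty$, which satisfy Lemma \ref{dich}(ii). In particular $\Gamma_0<K_0$. We pass to subsequences freely, and $o(1)$ refers to this sequence.

\subsection{A regular subset}

Let $A'\subset A$ have density at least $(\log|A|)^{-1/2}$, and let $q_v(r)=\Pb(\zeta_v(a)>r)$ for $a$ uniform in $A'$. Choose $a'$ uniformly among the elements of $A'$ in the class of $a$. Then $\Pb(\zeta_v(a),\zeta_v(a')>r)\geq q_v(r)^2$ and $\Pb(a=a')\leq(\log|A|)^{-1/2}$. Integrating over $v$ and $r>0$, we deduce from \eqref{hull} that
\begin{equation}\label{bounded}
\iint_{q_v(r)\geq\epsilon}q_v(r)^2\leq4K_0\qquad\text{for all }\epsilon\geq2(\log|A|)^{-1/4}.
\end{equation}

We choose $A'$ by an energy increment, as in the weak regularity lemma of Frieze and Kannan. Consider the following family $(S_\omega)_{\omega\in\Omega}$ of subsets of $A$. It contains the sets $\{\zeta_v>r\}$ and $\{p_v>r\}$, for $r>0$, with measure $w_v\,dr$. For infinite $v$, let $a^v\in\C$ be $e^{-M_v}$ times the image of $a$ under an embedding inducing $v$. The family also contains the sets $\{a:a^v\in\square_i\}$, with mass $w_v2^{-i}$, where $\square_1,\square_2,\dots$ are the dyadic squares.

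Let $\alpha\to0$ slowly. The energy of $A'$ is $\int_\Omega((d_\omega-\alpha)^+)^2$, where $d_\omega$ is the density of $S_\omega$ in $A'$. It is $O(1)$, by \eqref{hull} and \eqref{bounded}. Starting from $A$, pass repeatedly to a subset of relative density at least $\alpha$ whose energy is larger by at least $\alpha$. This stops after $O(1/\alpha)$ steps, at a set $A'$ of density at least $(\log|A|)^{-1/2}$. From now on, all random elements are uniform in $A'$.

If $X\subset A'$ has density in $[\alpha,1-\alpha]$, comparing $A'$ with $X$ and $A'\setminus X$ gives $\int_{d_\omega\geq\alpha}\Cov(1_X,1_{S_\omega})^2\leq\alpha$. For the other $X$, and when $d_\omega<\alpha$, the covariance has modulus at most $\alpha$. So if $\Omega'\subset\Omega$ has bounded measure, then, uniformly for $\phi:A'\to[0,1]$,
\begin{equation}\label{disc}
\int_{\Omega'}|\Cov(\phi,1_{S_\omega})|=o(1).
\end{equation}

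We may assume that $\Gamma_0$ converges, and that the integral in \eqref{bounded} tends to a limit $W(\epsilon)$ for each rational $\epsilon>0$. Put
$$W_0=\sup_\epsilon W(\epsilon),\qquad\Gamma_*=\max(W_0,\lim\Gamma_0,1/k)\leq4K_0.$$
Splitting the integral below at a second threshold, which tends to zero after $\epsilon$, gives
\begin{equation}\label{small}
\lim_{\epsilon\to0}\ \limsup_{|A|\to\infty}\ \epsilon\iint_{q_v(r)\geq\epsilon}q_v(r)=0.
\end{equation}
Let $\mu_v$ be the law of $a^v$. By \eqref{hull} and \eqref{bounded}, the averages of $\mu_v$ over the infinite places are tight on $\C\setminus\{0\}$. So we may assume that $\mu_v$, for a random infinite place $v$, converges in distribution to a random law $\mu$. By lower semicontinuity,
\begin{equation}\label{bars}
\bar W\leq W_0\leq\Gamma_*,\qquad\bar P\leq\lim\Pi\leq\Gamma_*/(C-2).
\end{equation}

For a fixed small rational $\epsilon$, put
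$$\tau_v=\max\big(1_\infty,\inf\{r\geq0:q_v(r)<\epsilon\}\big),\qquad\tilde y_v=\max(y_v,-\tau_v),\qquad\tilde\zeta_v=\min(\zeta_v,\tau_v).$$
Then $\Pb(\zeta_v>\tau_v)\leq\epsilon$ and $\int\tau_v\ll\epsilon^{-2}$.

\begin{lemma}\label{regular}
Take a bounded number of independent elements of $A'$, and any event $E$ whose probability is bounded below. Then $\int|\E(\Psi_v\mid E)-\E\Psi_v|=o(1)$ in each of the following cases.
\begin{enumerate}
\item[(i)] $\Psi_v$ is a function of the values of $\tilde y_v$, with Lipschitz constant $O_k(1)$ and $|\Psi_v|\ll_k\tau_v$.
\item[(ii)] The integral is over the infinite places, and $\Psi_v$ is a fixed bounded continuous function of the images $a^v$.
\end{enumerate}
\end{lemma}

\begin{proof}
Replace the arguments of $\Psi_v$, one at a time, by copies independent of $E$. At each stage, fix the other variables. We must then bound $\int|\Cov(\phi,\Psi_v)|$ for functions of one variable, where $\phi:A'\to[0,1]$ does not depend on $v$. In case (i), truncate $y_v$ from above at $T\tau_v$, at a total cost of $O_k(\Pi/T)$. Write the resulting function as the integral of its derivative, apply \eqref{disc}, and let $T\to\infty$. In case (ii), use tightness to approximate $\Psi_v$ by a step function on finitely many squares.
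\end{proof}

\subsection{Recovering a digit}

Take either form, with $\kappa$ and the $n_i$ fixed along the sequence. Let its parameters and digits be independent elements of $A'$. Let $\Theta_j$ be the bound of Lemma \ref{ultra} with $W_0$ and $\lim\Pi$ in place of $W$ and $P$. We write $\mathbf H$ for entropy and $\mathbf I$ for mutual information.

\begin{lemma}\label{decode}
If $\bar\Lambda_j+\Theta_j+2\lim\Pi<0$, then $\mathbf H(a_j\mid\xi,s_j)=o(\log|A|)$.
\end{lemma}

\begin{proof}
Write $a=a_j$ and $s=s_j$, and suppose that $\mathbf H(a\mid\xi,s)\geq\epsilon_0\log|A|$ along a subsequence. In this proof, implied constants may depend on $k$ and $\epsilon_0$, but not on $\epsilon$.

The difficulty is that \eqref{bounded} says nothing about rare zeros, which may account for most of the common divisor of $c$ and another parameter. We supply the missing information about $a$ at these places directly, and use the chain rule argument behind Shearer's inequality to see that this costs little entropy. For a large constant $T=O_k(1)$, put
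$$\mathcal R=\{v:\zeta_v(c)>T\tau_v\},\qquad\varrho_v=|c|_ve^{T\tau_v}.$$
Let $\mathcal S$ be the set of $v\in\mathcal R$ at which some parameter other than $c$ has $\zeta_v>\tau_v$. Define $d_v(x,x')$ to be $\log^+(|x-x'|_v/\varrho_v)$ at a finite place, and $\frac12\log(1+|x-x'|_v^2/\varrho_v^2)$ at an infinite place.

\begin{claim}\label{side}
There are a random variable $Z$ and a function $a^\circ$ of $(c,Z)$ such that
$$\mathbf I(a;Z\mid\xi,s)\ll\sqrt\epsilon\log|A|,\qquad\E\int_{\mathcal S}d_v(a,a^\circ)\ll\sqrt\epsilon.$$
\end{claim}

\begin{proof}
Condition on $c$, so that $\mathcal R$ is a fixed finite set. At a finite place, $d_v$ is an integral of indicators that $x$ and $x'$ lie in different balls. At an infinite place, it is a positive mixture of the kernels $1-\cos\langle u,x-x'\rangle$. So, on the finitely many points which can occur, $d_v(x,x')=\|\phi_v(x)-\phi_v(x')\|^2$ for a map $\phi_v$ into a Euclidean space. Put $t=\sqrt\epsilon\log|A|$. For $v\in\mathcal R$, let $Z_v$ be $\sqrt{tw_v}\,\phi_v(a)$ plus an independent standard Gaussian vector, and let $Z=(Z_v)$.

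Order $\mathcal R$ and expand $\mathbf I(a;Z\mid\xi,s)$ by the chain rule. For a fixed value of $\xi$, the term of $v$ is at most $\mathbf I(a;Z_v\mid Z_{<v})$, since $Z_v$ is independent of everything else given $a$. These bounds do not depend on the other parameters, and their sum is at most $\log|A|$. As $\Pb(v\in\mathcal S)\ll\epsilon$, the places in $\mathcal S$ contribute $O(\epsilon\log|A|)$. For $v\in\mathcal R\setminus\mathcal S$, \eqref{ratio} gives $d_v(a,s/\lambda_j)\ll1_\infty+p_\Sigma$. Comparison with a Gaussian centred at $\sqrt{tw_v}\,\phi_v(s/\lambda_j)$ bounds the term of $v$ by $\frac12tw_v\E(d_v(a,s/\lambda_j)\mid\xi)$. So these places contribute $O(t)$.

Let $a^\circ$ be the element of $A'$ whose noiseless vector is nearest to $Z$. The distance between the vectors of $a$ and $a^\circ$ is at most twice the largest modulus of $|A'|$ standard Gaussians. Hence $\E\int_{\mathcal R}d_v(a,a^\circ)\ll\log|A|/t=\epsilon^{-1/2}$. Since $\mathcal S$ is independent of $(a,Z)$, restricting to $\mathcal S$ multiplies this by $O(\epsilon)$.
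\end{proof}

For small $\epsilon$, we therefore have $\mathbf H(a\mid\xi,s,Z)\geq\frac12\epsilon_0\log|A|$. Let $E$ be the event that the value of $a$ has conditional probability at most $|A|^{-\epsilon_0/4}$ given $(\xi,s,Z)$. Then $\Pb(E)\geq\epsilon_0/5$. Let $(a_i')$ be a conditionally independent copy of the digits given $(\xi,s,Z,1_E)$, and write $a'=a_j'$. Then $\Pb(a=a'\mid E)=o(1)$, and whenever $a\neq a'$,
\begin{equation}\label{product}
\int f_v=0,\qquad\text{where }f_v=\log|(a-a')/c|_v.
\end{equation}

Let $\mathcal V_2$ be the set of infinite places with $\tau_v\leq\epsilon^{-3}$, and let $\mathcal V_1$ be the set of all other places. The infinite places in $\mathcal V_1$ have total weight $O(\epsilon)$. For $v\in\mathcal V_1$, form $\bar g$, $D$ and $\Phi_v$ from $\tilde y_v$ as in Section 3.2, and let $D'$ be the value of $D$ for the new digits. For a large number $T'$, put
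$$F_v=\begin{cases}\tilde\zeta_v(c)-\bar g+D+D'-\big(\min(\tilde\zeta_v(a),\tilde\zeta_v(a'))-\bar g\big)^+&(v\in\mathcal V_1),\\ \max\big(-T',\min(f_v,\epsilon^{-3}+1)\big)&(v\in\mathcal V_2).\end{cases}$$

Call $v$ \emph{bad} if some parameter has $\zeta_v>\tau_v$. At any other place,
\begin{equation}\label{good}
f_v\leq F_v+p_v(a)+p_v(a'),
\end{equation}
apart from an error $O(1)$ at the infinite places of $\mathcal V_1$. On $\mathcal V_2$ this follows from \eqref{crude}. On $\mathcal V_1$ it follows from the triangle inequality for $a-a'$, provided that the last term of $F_v$ is non-zero or that $\max(D,D')=\bar g$. In the remaining case $z>0$, so the factors $1+n_ic/b$ are units, and we use $a-a'=\sum_{i<j}(\lambda_i/\lambda_j)(a_i'-a_i)$. (At an infinite place, either these factors have modulus between $1/2$ and $2$, or $\bar g=O(1)$.)

At a bad place, \eqref{good} holds with an error
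$$O\big(1_\infty+p_\Sigma+\tilde\zeta_{(2)}+\tilde\zeta_v(a)\big)+1_{\{v\in\mathcal S\}}d_v(a,a').$$
Indeed, \eqref{first} bounds $F_v^-$ on $\mathcal V_1$, and \eqref{crude} bounds $f_v^+$ if $\zeta_{(2)}\leq\tau_v$ or $v\notin\mathcal R$. Otherwise $v\in\mathcal S$ and $\tilde\zeta_{(2)}=\tau_v$, and we have $f_v\leq T\tau_v+d_v(a,a')$. By independence and Claim \ref{side}, the integral of this error over the bad places has mean
$$O\Big(\sqrt\epsilon+\epsilon\iint_{q_v(r)\geq\epsilon}q_v(r)\Big).$$
Since $\int|F_v|$ is bounded for fixed $\epsilon$ and $T'$, the event $a=a'$ is negligible. So \eqref{product} and \eqref{small} give
\begin{equation}\label{total}
0\leq\int\E(F_v\mid E)+2\Pi+o(1)+o_{\epsilon\to0}(1).
\end{equation}

Consider $\mathcal V_1$. If $x$ is the conditional probability that $\tilde\zeta_v(a)>r$, then the conditional probability that this holds for both $a$ and $a'$ is $x^2\geq2qx-q^2$, for any $q$. Hence $\E(F_v\mid E)\leq\E(\Phi_v\mid E)$. By Lemmas \ref{regular}(i) and \ref{ultra}, $\mathcal V_1$ contributes at most $\Theta_j+o(1)$ to \eqref{total}.

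For $v\in\mathcal V_2$, let $\nu_v$ be the joint law, given $E$, of the images at $v$ of $\xi$ and of the two tuples of digits $\mathbf a,\mathbf a'$. By tightness, we may assume that the distribution of $(\mu_v,\nu_v)$ over $\mathcal V_2$ converges. The first marginal of the limit has mass $1-O(\epsilon)$, and it is dominated by the distribution of $\mu$. For almost every limit pair $(\mu,\nu)$, the following hold under $\nu$.
\begin{itemize}
\item Each of $(\xi,\mathbf a)$ and $(\xi,\mathbf a')$ has independent coordinates of law $\mu$, by Lemma \ref{regular}(ii).
\item The two tuples give the same value of $s$.
\item $\E_\nu\,\phi(\xi,\mathbf a)\overline{\phi(\xi,\mathbf a')}\geq0$ for every bounded $\phi$. For continuous $\phi$ this is inherited from conditional independence, and the general case follows by approximation in $L^2$.
\end{itemize}
Take $\phi$ to be $e^{i\langle u,a\rangle}-\E(e^{i\langle u,a\rangle}\mid\xi,s)$, multiplied by any indicator function of $\xi$. We find that, given $\xi$, the mean of $1-\cos\langle u,a-a'\rangle$ under $\nu$ is at most its mean for copies which are conditionally independent given $(\xi,s)$. The same is then true of $\log(\varrho^2+|a-a'|^2)$ for each $\varrho>0$. Letting $\varrho\to0$ gives $\E_\nu f\leq\Lambda_j(\mu)$.

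Now let $|A|\to\infty$, then $T'\to\infty$, and then $\epsilon\to0$. Since $\Lambda_j^+$ is integrable, the contribution of $\mathcal V_2$ to \eqref{total} is at most $\bar\Lambda_j$ in the limit. Thus $0\leq\bar\Lambda_j+\Theta_j+2\lim\Pi$, contrary to the hypothesis.
\end{proof}

\section{Proof of Theorem \ref{main}}

By \eqref{BRN}, we may assume that $k$ is large in terms of the constants \eqref{order}, which depend only on $\delta$. We show that every sequence of sets with $|A|\to\infty$ has a subsequence on which $|mA^{(k)}|\geq|A|^{k-o(1)}$ with $m\ll_Ck^{1+O(\delta)}$. Since $|mA^{(k)}|$ is non-decreasing in $m$ and $\delta$ is arbitrary, this proves the theorem. By Lemma \ref{dich}, we may assume that we are in the setting of Section 4.

Suppose that one of the forms satisfies the hypothesis of Lemma \ref{decode} for all $1\leq j<k$. Recovering the digits from the last to the first gives, for each $n\leq k$,
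$$\mathbf H(a_0,\dots,a_{n-1}\mid\xi,s_{n-1})\leq\sum_{j<n}\mathbf H(a_j\mid\xi,s_j)=o(\log|A|).$$
Hence, for all but a proportion $o(1)$ of the choices of $\xi$,
\begin{equation}\label{large}
|\lambda_0\cdot A'+\dots+\lambda_{n-1}\cdot A'|\geq|A|^{n-o(1)}.
\end{equation}

By Lemmas \ref{ultra} and \ref{complex} and \eqref{bars}, the quantity in Lemma \ref{decode} for Form I is at most $-c_*\bar U+O(\Gamma_*)+O_N(\Gamma_*/C)$. This is negative if $\bar U\geq K_2\Gamma_*$, for a suitable absolute constant $K_2$. In that case, multiplying the set in \eqref{large} with $n=k$ by $c_1\cdots c_{k-1}$ shows that $|kA^{(k)}|\geq|A|^{k-o(1)}$.

So suppose that $\bar U<K_2\Gamma_*$. Use Form II, with $\kappa=K_3\delta\Gamma_*$ for a large absolute constant $K_3$, and with the $n_i$ given by Lemma \ref{complex}. Note that $\kappa\leq1$, as $\delta$ is small. The quantity in Lemma \ref{decode} is at most
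$$-\kappa/2+O(\delta)(\Gamma_*+\kappa)+O_N(\Gamma_*/C)\quad(j>j_0),\qquad-\tfrac14\log N+O_{j_0}(1)\quad(j\leq j_0).$$
Both are negative, so \eqref{large} holds. Let $n$ be the least even integer with $n\geq50\log k/\Gamma_*$. Then $n_i\ll_Nk^{O(\delta)}$ for all $i<n$. If $n\geq k$, we use \eqref{large} with $k$ digits, multiply by $c^{k-1}$, and are done.

It remains to treat $n<k$. In this case $\Gamma_*>1/k$, so $\Gamma_*$ equals $\lim\Gamma_0$ or $W_0$. By Lemma \ref{regular}(i), for each fixed $\epsilon$ we have $\int\min(\tilde\zeta_v(b),\tilde\zeta_v(c))\geq W(\epsilon)-o(1)$ with probability $1-o(1)$. In view of \eqref{hull} and $\Gamma(b,c)\geq\Gamma_0$, we can therefore fix $\xi$ so that \eqref{large} holds, $(b,c)$ is oriented, and $\Gamma=\Gamma(b,c)\geq\Gamma_*/2$. Let
$$\Sigma=c^{n-1}\cdot(\lambda_0\cdot A'+\dots+\lambda_{n-1}\cdot A').$$
Its elements are sums of $m_0=\sum_{i<n}(1+n_i)\ll_Nnk^{O(\delta)}$ products. Each product consists of $n-1-w$ factors from $\{b,c\}$, a further $w$ parameters, and one digit. Put
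$$B_v=(n-1-w)\log\max(|b|_v,|c|_v)+(w+1)M_v+1_\infty\log m_0.$$
Since $\Gamma_*\leq4K_0$, we have $n\gg\log k$, so $n$ is large in terms of $L$ and $w$. By \eqref{hull}, every $\sigma\in\Sigma$ satisfies
$$\int(\log|\sigma|_v-B_v)^+\leq\big(n+w(Lw+2)\big)\Pi\leq\frac{n\Gamma}{1000}.$$
Moreover $0.1n\Gamma\geq2.5\log k\geq\log m_0+K_1\log C$, and so
$$\int B_v=nh_0-(n-1-w)\Gamma+\log m_0\leq n(h_0-0.8\Gamma)-K_1\log C.$$
Lemma \ref{glue}, with $r=\lceil k/n\rceil$, now gives
$$\Big|\sum_{j<r}\sum_{i<n}(\beta_j\lambda_i)\cdot A'\Big|\geq|A|^{rn-o(1)}.$$
Deleting the $rn-k$ summands with $nj+i\geq k$ loses a factor of at most $|A|^{rn-k}$. After multiplication by $c^{k-1}$, what remains is a subset of $mA^{(k)}$ of size at least $|A|^{k-o(1)}$, for some
$$m\leq201C\,r\,m_0\ll_Ck^{1+O(\delta)}.$$
This completes the proof.\qed

\end{document}
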